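\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sE}{\mathscr E}
\newcommand{\sH}{\mathscr H}
\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
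\newcommand{\sZ}{\mathscr Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\gd}{\gamma d}
\newcommand{\wh}{\widehat}
\newcommand{\hess}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}
\title[Invariance of the $\Gamma$-dimension]{Deformation Invariance of the $\Gamma$-Dimension\\ and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Campana and Claudon conjectured that the $\Gamma$-dimension is constant in smooth families of compact K\"ahler manifolds. Deng, Mese and Wang showed that it is lower semicontinuous in projective families with linear fundamental group. We prove the conjecture in all dimensions, with no hypothesis on the fundamental group. For families that are not projective, the proof uses the recent abelianity theorem for special manifolds. In projective families we obtain the same invariance for every characteristic quotient of the fundamental group.

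It follows that bigness of the fundamental group passes from one fiber to all fibers, and that the general fibers of the Shafarevich maps are deformation equivalent. The main tool is a multiplicity estimate for Wronskians of $L^2$ holomorphic functions on infinite coverings.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Shafarevich's question on the holomorphic convexity of universal coverings has a positive answer for projective manifolds with linear fundamental group \cite{Eys04,EKPR12}. For general groups a counterexample has been announced \cite{OAI26b}. The bimeromorphic version of the expected fibration, due to Campana \cite{Cam94} and Koll\'ar \cite{Kol93}, exists in all cases. Its behavior in families is the subject of a question of Koll\'ar \cite[\S18.4]{Kol95} and of two conjectures, both of which we prove here.

\subsection{Big fundamental groups in families}
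By a \emph{family of compact K\"ahler manifolds} we mean a proper holomorphic submersion $f:\sX\to\bD$ onto the unit disk whose fibers $X_t$ are connected and K\"ahler. The total space need not be K\"ahler. The fundamental group of a compact K\"ahler manifold is \emph{big} if no compact subvariety of positive dimension passes through a very general point of the universal covering.

De Oliveira, Katzarkov and Ramachandran \cite{dOKR02} conjectured that bigness survives small deformations. Claudon \cite{Cla10} proved this for surfaces. Deng, Mese and Wang \cite[Theorem A]{DMW24} proved it for projective families in which $X_0$ carries a big complex local system. Our first result needs no local system and applies to all fibers. In particular, bigness is a closed condition as well as an open one.

\begin{thmx}\label{A}
In a family of compact K\"ahler manifolds, if one fiber has big fundamental group, then so does every fiber.
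\end{thmx}

\subsection{Invariance of the $\Gamma$-dimension}
For a normal subgroup $H\triangleleft\pi_1(X)$, write $X^H:=\widetilde X/H$ for the associated Galois covering.

\begin{thm}[\cite{Cam94,Kol93}]\label{CK}
Let $X$ be a compact K\"ahler manifold and $H\triangleleft\pi_1(X)$. There is a meromorphic fibration $\gamma_{(X,H)}:X\dashrightarrow\Gamma_H(X)$, restricting to a proper submersion on a dense Zariski open set $X^\circ$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The connected components of the preimages in $X^H$ of the fibers of $\gamma_{(X,H)}|_{X^\circ}$ are compact.
\item For very general $x\in X^H$, the component $Y_x$ through $x$ contains every connected compact analytic subset through $x$.
\end{enumerate}
\end{thm}

\begin{dfn}
The map $\gamma_{(X,H)}$ is the \emph{$\Gamma$-reduction}, or \emph{Shafarevich map}, and $\gd(X,H):=\dim\Gamma_H(X)$ is the \emph{$\Gamma$-dimension}. We omit $H$ when it is trivial. We call the manifolds $Y_x$ the \emph{$H$-fibers}. They have trivial normal bundle of rank $\gd(X,H)$.
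\end{dfn}

\begin{conjecture}[Campana--Claudon, {\cite[Conjecture 2]{Cla10}}]\label{conj}
The function $t\mapsto\gd(X_t)$ is constant in a smooth proper K\"ahler family.
\end{conjecture}

Claudon \cite{Cla10} treated surfaces, and threefolds not of general type. Deng, Mese and Wang obtained constancy when $\pi_1$ has an almost faithful reductive representation that is rigid and integral. They also obtained lower semicontinuity in projective families with linear $\pi_1$ \cite[Theorems B and C]{DMW24}; see the survey \cite{Den25}. (The projective case was announced in the 2007 preprint arXiv:0706.3318, but the later papers \cite{Cla10,DMW24} treat it as open.) Our main result is the following. It contains Theorem~\ref{A}, since $\pi_1(X)$ is big exactly when $\gd(X)=\dim X$.

\begin{thmx}[=Theorem \ref{thm:kahler}]\label{B}
In every family of compact K\"ahler manifolds, $t\mapsto\gd(X_t)$ is constant. Thus Conjecture~\ref{conj} holds.
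\end{thmx}

For projective families we can also pass to quotients of the fundamental group.

\begin{thmx}[see Theorem \ref{key}]\label{C}
Let $f:\sX\to\bD$ be a smooth projective family, and let $H$ be a characteristic subgroup of $\pi_1(\sX)=\pi_1(X_t)$. Then $t\mapsto\gd(X_t,H)$ is constant.
\end{thmx}

For instance, $H$ may be trivial, or the common kernel of all reductive representations of a given rank. So both semicontinuous functions in \cite[Theorem C]{DMW24} are constant.

\begin{rem}\label{rem:sharp}
Theorem~\ref{C} fails for arbitrary normal subgroups. Let $X_t$ be the abelian surface whose period lattice is spanned by $(1,0)$, $(0,1)$, $(\sqrt{-1},t/2)$ and $(t/2,\sqrt{-1})$. Let $H$ be spanned by the first and third vectors. Then $X_0^H$ is the product of an elliptic curve and $\bC$, while $X_t^H\simeq(\bC^*)^2$ for $t\ne0$.
\end{rem}

\begin{rem}
The proof of Theorem~\ref{B} uses the abelianity theorem for special compact K\"ahler manifolds \cite{OAI26a}, which is at present a preprint. It enters only through Theorem~\ref{abelianity}. Theorem~\ref{C}, and hence everything we state for projective families, is independent of it.
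\end{rem}

Once the dimension is constant, the fibers themselves deform. This answers Koll\'ar's question at a general point of each $X_t$.

\begin{corx}[see Proposition \ref{stable}]\label{D}
In a family of compact K\"ahler manifolds, the general fibers of the maps $\gamma_{X_t}$, $t\in\bD$, are all deformation equivalent.
\end{corx}

Let us describe the proof of Theorem~\ref{C}. Suppose that $d=\gd(X_0,H)$ is smaller than the value $e$ on a very general fiber. We place the fibers in an algebraic family. The covering extends over this family because $H$ is characteristic. On the covering, $L^2$ functions with one fixed weight have arbitrary jets in $e$ directions. Their Wronskians of order $N$ therefore define a nontrivial plurisubharmonic function downstairs, of logarithmic growth of order $N^{e+1}$. This bounds the vanishing order of the Wronskians by $O(N^{e+1})$. On the other hand, the $\ell$-th infinitesimal neighborhood of an $H$-fiber of $X_0$ carries only $O(\ell^{d+1})$ sections. This forces a much larger vanishing order.

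The use of $L^2$ sections to detect noncompact subvarieties of a covering goes back to Gromov and Koll\'ar (see \cite{Kol95}), Napier--Ramachandran \cite{NR98} and Takayama \cite{Tak01}. Proposition~\ref{jets} is in that spirit; \cite{DD19} is a counterpart for finite coverings. Comparing a local and a global estimate for a determinant is a familiar device in Diophantine geometry \cite{BP89,Bos01}. In the K\"ahler case we combine the algebraic reduction with the abelianity theorem, as Jiang and Li \cite{JL26} do in their work on K\"ahler groups. Lemma~\ref{hodge} is essentially contained in their paper.

\subsection{An application to hyperbolicity}
A projective manifold is \emph{pseudo-Brody hyperbolic} if all its nonconstant entire curves lie in one proper Zariski closed subset. A representation $\varrho$ of $\pi_1(X)$ is \emph{big} if $\gd(X,\ker\varrho)=\dim X$. Theorem~\ref{C} extends \cite[Theorem D]{DMW24} from small deformations to whole families.

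\begin{corx}\label{E}
Let $f:\sX\to\bD$ be a smooth projective family such that $\pi_1(X_0)$ has a big reductive complex representation. If one fiber is pseudo-Brody hyperbolic, then all fibers are.
\end{corx}

\subsection{Notation and conventions}
\begin{enumerate}[label=(\alph*)]
\item For a family $f:\sX\to\bD$, we put $n:=\dim X_t$ and $G:=\pi_1(\sX)=\pi_1(X_t)$. We keep the symbol $\bD$ after shrinking a disk around $0$.
\item \emph{Very general} means outside a countable union of proper closed analytic subsets. Thus a very general $t\in\bD$ is one outside a countable set.
\item A \emph{meromorphic fibration} is a dominant meromorphic map whose general fiber, on a smooth model where the map is holomorphic, is connected. Its \emph{fiber group} is the image of the fundamental group of that fiber in the fundamental group of the source. This is a normal subgroup.
\item We write \emph{snc} for simple normal crossing. A \emph{meridian} is a small loop around a general point of a prime divisor.
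\end{enumerate}

\section{The generic $\Gamma$-dimension of a family}

This section recalls the known half of the problem (cf.\ \cite{Cla10}), in the form needed later.

\begin{lem}\label{generic}
Let $f:\sX\to\bD$ be a family of compact K\"ahler manifolds and $H\triangleleft G$. There are an integer $k$ and an irreducible analytic family $\sB$ of compact connected $k$-cycles in $\sX^H$, with irreducible general member, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the incidence variety $\sZ\subset\sB\times\sX^H$ is proper and surjective over $\sX^H$;
\item $\gd(X_t,H)\le n-k$ for all $t$, with equality for very general $t$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the irreducible components $\sB$ of the Barlet space \cite{Bar75} of compact cycles of $\sX^H$ which contain a reduced irreducible cycle. There are countably many. The general member of such a $\sB$ is irreducible. Hence every member is connected, and so lies in some $X_t^H$.

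By the Kodaira--Spencer stability theorem and a partition of unity on $\bD$, there is a hermitian metric on $\sX$ which is K\"ahler on each fiber. All members of $\sB$ are homologous, so their volumes are bounded over compact subsets of $\bD$. By Lelong's lower bound for the volume of an analytic set in a ball, so are their diameters. The members meeting a given compact set thus form a compact subset of $\sB$ \cite{Lie78}. Therefore $\sZ\to\sX^H$ is proper, and its image is analytic.

If this image is not all of $\sX^H$, it contains $X_t^H$ for only countably many $t$. Among the components for which it is all of $\sX^H$, choose one whose members have the largest dimension $k$. Then (ii) follows from Theorem~\ref{CK}.
\end{proof}

We write $\gd(\sX/\bD,H):=n-k$ for this generic value. It is unchanged by shrinking $\bD$ and by a base change $t\mapsto t^b$.

\section{Wronskians of $L^2$ functions on coverings}

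The goal of this section is the multiplicity estimate of Proposition~\ref{mult}.

\subsection{Some preliminaries on coverings of affine varieties}\label{affine}
Let $\cU\subset\bC^R$ be a smooth irreducible closed subvariety, with an \'etale morphism $(\xi_1,\dots,\xi_p):\cU\to\bC^p$. Put
\[
\partial_i:=\partial/\partial\xi_i,\qquad \varphi(y):=\log(1+|y|^2),\qquad \cU_q:=\{\xi_{q+1}=\dots=\xi_p=0\}.
\]
Let $\wh\cU\to\cU$ be an unramified covering; it is a Stein manifold. Let $\wh\cU_q$ be the preimage of $\cU_q$. If $M$ is a union of components of $\wh\cU_q$ and $m\in\bN$, define the Hilbert space
\[
\cO_m(M):=\Big\{s\in\cO(M)\ \Big|\ \|s\|^2:=\int_M|s|^2e^{-m\varphi}\,d\lambda<\infty\Big\},
\]
where $d\lambda$ is Lebesgue measure in the coordinates $\xi_1,\dots,\xi_q$.

\begin{lem}\label{basic}
There is an integer $c\ge1$ such that the following hold for all $m$.
\begin{enumerate}[label=\textup{(\roman*)}]
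\item Every $s\in\cO_m(M)$ satisfies $|s|\le C_m\|s\|e^{(m+c)\varphi}$.
\item If $\Phi$ is a holomorphic map from $\wh\cU$ to a Hilbert space and $\|\Phi\|=O(e^{m\varphi})$, then $\|\partial_i\Phi\|=O(e^{(m+c)\varphi})$.
\item For $q\le q'$, every element of $\cO_m(\wh\cU_q)$ extends to an element of $\cO_{m+c}(\wh\cU_{q'})$.
\end{enumerate}
\end{lem}

\begin{proof}
The commuting fields $\partial_i$ are restrictions of polynomial vector fields on $\bC^R$. Their flows therefore give, around each $y\in\wh\cU$, an embedded $\xi$-polydisk of radius $c_0e^{-c_1\varphi(y)}$ on which the oscillation of $\varphi$ is uniformly bounded. The mean value inequality gives (i), and Cauchy's inequality gives (ii).

Part (iii) is the Ohsawa--Takegoshi--Manivel theorem \cite[Theorem 4.1]{Dem00}, applied to top degree forms on $\wh\cU_{q'}$. Indeed, let $r=q'-q>0$. View $\xi''=(\xi_{q+1},\dots,\xi_{q'})$ as a section of the trivial bundle with the metric $\varepsilon e^{-c_2\varphi}$, chosen so that its norm $|\xi''|$ is at most $e^{-1}$. With $m'=m+(r+1)c_2$ we have
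\[
\hess\big(m'\varphi+r\log|\xi''|^2\big)\ge c_2\hess\varphi\ge0 ,
\]
which is the curvature hypothesis of that theorem. It extends $s$ as soon as the integral $\int|s|^2e^{-(m'-rc_2)\varphi}d\lambda$ is finite. The extension is square integrable for the weight $e^{-m'\varphi}|\xi''|^{-2r}(\log|\xi''|)^{-2}$, hence for $e^{-m'\varphi}$.
\end{proof}

\subsection{Generation of jets}\label{setting}
Let $1\le e\le a\le p$. Let $X$ be a compact K\"ahler manifold, $H\triangleleft\pi_1(X)$ and $Q:=\pi_1(X)/H$. We assume the following.
\begin{enumerate}[label=(\alph*)]
\item $U:=\cU_a$ is connected, and $\wh U$ is a component of $\wh\cU_a$ which is Galois over $U$ with group $Q$.
\item $\pi$ is a dominant meromorphic map from $X$ to the closure of $U$ in $\bP^R$. Over a dense Zariski open subset of $X$ it lifts to a $Q$-equivariant holomorphic map $\wh\pi$ from $X^H$ to $\wh U$.
\item $x\in X^H$ is a point as in Theorem~\ref{CK}(ii) at which $\wh\pi$ is defined and submersive, and $y:=\wh\pi(x)$ lies in $\wh\cU_0$.
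\item The image under $\wh\pi$ of a neighborhood of $x$ in $Y_x$ meets $\wh\cU_e$ only at $y$.
\end{enumerate}
By Lemma~\ref{basic}(iii), the space $V:=\cO_c(\wh U)$ contains a function which does not vanish at $y$.

\begin{lem}\label{baselocus}
Let $V'\subset V$ be a subspace of finite codimension. Near $x$, the common zeros of the functions $s\circ\wh\pi$, $s\in V'$, lie in $Y_x$.
\end{lem}

\begin{proof}
Choose a smooth modification $X'\to X$, isomorphic near the image of $x$, on which $\pi$ is holomorphic. Let $\sigma\in H^0(\bP^R,\cO(1))$ define the hyperplane at infinity, so that $|\sigma|^2=e^{-\varphi}$. By Lemma~\ref{basic}(i), the section $\wh\pi^*(\sigma^{4c}s)$ is bounded by $C\|s\|$. It therefore extends to $X'^H$.

These sections generate a $Q$-invariant coherent ideal, which descends to $X'$ and is trivial near $x$. After further blow-ups away from the image of $x$, this ideal is invertible. Dividing by it, we realize $V$ as a base point free space of sections on $X'^H$ of a hermitian line bundle pulled back from $X'$. This realization is $Q$-equivariant, and continuous for locally uniform convergence.

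For $z\in X'^H$, let $\mathrm{ev}_z\in V^*$ be evaluation in a unit frame. The function $\|\mathrm{ev}_z\|$ is $Q$-invariant. As $X'$ is compact and there are no base points, it has a positive lower bound.

Let $Z\subset X'^H$ be the common zero set of $V'$, and suppose that $Z$ is not compact. Then it contains points $z_i=g_iw_i$, with distinct $g_i\in Q$ and with $w_i$ in a fixed compact set. For $s\in V$, the translates $g_i^*s$ tend weakly to $0$ in $V$, because $Q$ acts properly on $\wh U$ and preserves the measure. By Montel's theorem they tend to $0$ locally uniformly on $X'^H$. Thus $\mathrm{ev}_{z_i}\to0$ weakly. These functionals lie in the annihilator of $V'$, which is finite dimensional. So they tend to $0$ in norm, a contradiction.

Hence $Z$ is compact. If it contains $x$, its connected component through $x$ maps into $Y_x$ by Theorem~\ref{CK}(ii).
\end{proof}

For $\alpha\in\bN^e$, write $\partial^\alpha:=\partial_1^{\alpha_1}\cdots\partial_e^{\alpha_e}$.

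\begin{proposition}\label{jets}
Under assumptions \textup{(a)--(d)}, there is an integer $m$ such that the functionals $s\mapsto\partial^\alpha s(y)$, $\alpha\in\bN^e$, are linearly independent on $\cO_m(\wh\cU)$.
\end{proposition}

\begin{proof}
Let $T\subset\wh U$ be the component of $\wh\cU_e$ through $y$, and let $N\ge e$. Apply Lemma~\ref{baselocus} to the functions in $V$ that vanish to order at least $N$ at $y$. By (c) and (d), finitely many of them, say $s_1,\dots,s_l$, have $y$ as an isolated common zero on $T$. On $T$ put
\[
\psi:=\log\sum|s_i|^2+\varphi .
\]
Then $\hess\psi\ge\hess\varphi>0$. Also $\psi\le(4c+1)\varphi+O(1)$ everywhere, and $\psi\le2N\log|\xi|+O(1)$ near $y$.

Let $P$ be a polynomial in $\xi_1,\dots,\xi_e$. Let $\chi$ be a cut-off function equal to $1$ near $y$, whose support contains no other common zero of the $s_i$. H\"ormander's estimate for $(e,1)$-forms on the Stein manifold $T$ \cite{Dem82} gives a function $v$ with
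\[
\bar\partial v=\bar\partial(\chi P),\qquad\int_T|v|^2e^{-\psi}d\lambda<\infty .
\]
Near $y$, the function $v$ is holomorphic and vanishes to order greater than $N-e$. So $\chi P-v$ belongs to $\cO_{4c+1}(T)$ and has the same $(N-e)$-jet as $P$. Extend it by zero to the other components of $\wh\cU_e$, and then to $\wh\cU$ by Lemma~\ref{basic}(iii). Since $N$ and $P$ are arbitrary, $m=5c+1$ works.
\end{proof}

\subsection{A multiplicity estimate}\label{wronskian}
Assume now that $\wh\cU\to\cU$ is Galois, and fix $m$. Let $\sH:=\cO_m(\wh\cU)^*$, and let $\Phi:\wh\cU\to\sH$ be the evaluation map. It is holomorphic, and equivariant for the unitary action of the deck group on $\sH$. By Lemma~\ref{basic},
\begin{equation}\label{growth}
\|\partial^\alpha\Phi\|\le C_\alpha\, e^{(m+c+c|\alpha|)\varphi}.
\end{equation}

\begin{dfn}
For $N\ge1$, put $h_N:=\#\{\alpha\in\bN^e:|\alpha|<N\}\ge N^e/e!$ and
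\[
W_N:=\Big\|\bigwedge_{|\alpha|<N}\partial^\alpha\Phi\Big\| .
\]
The function $W_N$ is invariant under the deck group, and we regard it as a function on $\cU$.
\end{dfn}

The conclusion of Proposition~\ref{jets} implies that $W_N\not\equiv0$ for all $N$.

\begin{proposition}\label{mult}
Assume that $W_N\not\equiv0$ for all $N$. Let $j:\bD^*\times\bD^q\to\cU$ be a holomorphic submersion, and let $z$ be the coordinate on $\bD^*$. There is a constant $C$, independent of $N$, with the following property: if $|z|^{-\nu}\,W_N\circ j$ is locally bounded on $\bD\times\bD^q$, then $\nu\le CNh_N$.
\end{proposition}

\begin{proof}
We may assume $\nu\ge0$. Put $\kappa_N:=(m+c)Nh_N$. By \eqref{growth}, $\kappa_N^{-1}\log W_N-\varphi$ is bounded above. Let $v_N$ be $\kappa_N^{-1}\log W_N$ minus the constant that makes $\sup_\cU(v_N-\varphi)=0$.

The function $v_N$ is plurisubharmonic. So $v_N-\varphi$ extends to a $\theta$-plurisubharmonic function on a desingularization of the projective closure of $\cU$, where $\theta$ is the pull-back of the Fubini--Study form. Such functions with supremum $0$ form a compact set in $L^1$. The image under $j$ of
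\[
B:=\{(z,w):\tfrac18<|z|<\tfrac14,\ |w|<\tfrac12\}
\]
is open. Hence $\sup_Bv_N\circ j\ge-C_1$, with $C_1$ independent of $N$.

By assumption, $v_N\circ j-(\nu/\kappa_N)\log|2z|$ extends plurisubharmonically across $z=0$. On $\{|z|=\frac12,\ |w|\le\frac12\}$ it is at most the maximum $C_2$ of $\varphi\circ j$ on that set. The maximum principle gives $v_N\circ j\le C_2-(\nu/\kappa_N)\log2$ on $B$. Thus $\nu\log2\le(C_1+C_2)\kappa_N$.
\end{proof}

\section{Invariance of the $\Gamma$-dimension: projective case}

We prove a statement which covers Theorem~\ref{C} and also the algebraic part of a K\"ahler family.

\begin{thm}\label{key}
Let $f:\sX\to\bD$ be a family of compact K\"ahler manifolds. Let $\pi:\sX\dashrightarrow\sA$ be a meromorphic fibration over $\bD$, with $\sA\to\bD$ projective, and let $K\triangleleft G$ be its fiber group. Let $H\supset K$ be a subgroup such that $H/K$ is characteristic in $G/K$. Then
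\[
\gd(X_0,H)=\gd(\sX/\bD,H).
\]
\end{thm}

Theorem~\ref{C} follows by taking $\pi$ to be the identity and moving the origin to an arbitrary point of $\bD$.

For the rest of this section put
\[
Q:=G/H,\qquad d:=\gd(X_0,H),\qquad e:=\gd(\sX/\bD,H),\qquad a:=\dim\sA-1 .
\]
By Lemma~\ref{generic}, $d\le e$. We suppose that $d<e$ and derive a contradiction.

\subsection{Choice of a model}
After the base change $t\mapsto t^2$, we have $T_\sX|_{X_0}=T_{X_0}\oplus\cO_{X_0}$. Fix an $H$-fiber $F\subset X_0^H$. Its normal bundle in $\sX^H$ is then trivial of rank $d+1$. Let $\sX_1$ be the blow-up of $\sX$ along the image of $F$, which is a smooth fiber of $\gamma_{(X_0,H)}$.

Take a smooth modification of $\sX_1$ on which $\pi$ is holomorphic, and flatten it by a projective modification of $\sA$ \cite{Hir75}. Resolve the new base together with the discriminant, and normalize the main component of the fiber product. After shrinking $\bD$, we obtain the following.
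\begin{enumerate}[label=(\arabic*)]
\item $\sA$ is a closed submanifold of $\bP^{R_0}\times\bD$, smooth over $\bD^*$, with fibers $A_t$.
\item There is a normal modification $\sX_2\to\sX_1$ such that $\pi:\sX_2\to\sA$ is holomorphic and equidimensional.
\item There are prime divisors $\Delta_i\subset\sA$ dominating $\bD$ such that $(A_0)_{\rm red}+\sum\Delta_i$ is snc, and $\sum\Delta_i$ is relatively snc over $\bD^*$. Over $\sA^\circ:=\sA\setminus(A_0\cup\bigcup\Delta_i)$, the map $\pi$ is smooth with connected fibers.
\end{enumerate}

By the homotopy sequence of $\pi$, the map $\pi_1(\pi^{-1}\sA^\circ)\to G/K$ factors through a homomorphism
\[
\rho:\pi_1(\sA^\circ)\to G/K .
\]
Each boundary component of $\sA^\circ$ is dominated by a prime divisor of $\sX_2$, whose meridian is trivial in $G$. So $\rho$ sends every boundary meridian to an element of finite order. Let $m_i$ be this order for $\Delta_i$. For $t\ne0$ put $U_t:=A_t\cap\sA^\circ$.

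\begin{lem}\label{orbifold}
For very general $t$, the map $\rho:\pi_1(U_t)\to G/K$ is surjective. Its kernel is normally generated by the $m_i$-th powers of the meridians of the components of the divisors $\Delta_i\cap A_t$.
\end{lem}

\begin{proof}
The map $\sX_2\to\sX$ is an isomorphism outside a subset of $\sX$ of codimension at least two. For very general $t$, this subset meets $X_t$ in codimension at least two. Its complement $X_t'\subset X_t$ then has fundamental group $G$. Consider
\[
\pi_1(X_t'\cap\pi^{-1}U_t)\twoheadrightarrow\pi_1(\pi^{-1}U_t)\to G .
\]
The composite is onto. Its kernel is normally generated by the meridians of the prime divisors of $X_t'$ lying over $\bigcup\Delta_i$. By equidimensionality, each such divisor dominates a component of some $\Delta_i\cap A_t$. Dividing by the fundamental group of a fiber of $\pi$, we see that $\rho|_{\pi_1(U_t)}$ is onto and that its kernel is normally generated by powers of meridians. A power of a meridian of $\Delta_i\cap A_t$ lies in the kernel exactly when $m_i$ divides the exponent.
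\end{proof}

\subsection{Passing to an algebraic family}\label{algebraic}
The flat families $\sA$ and $\Delta_i$ define a holomorphic map from $\bD$ to a product of Hilbert schemes. Let $\overline S$ be a projective desingularization of the Zariski closure of its image. The map lifts to $\iota:\bD\to\overline S$, with Zariski dense image. Let $\sE_i\subset\sY$ be the pull-backs to $\overline S$ of the universal families.

Choose a dense Zariski open set $S\subset\overline S$ over which $\sY$ is smooth with connected fibers and $\sum\sE_i$ is a relatively snc divisor. By Artin's theorem on good neighborhoods \cite{Art73}, we may assume that $S$ is aspherical. Put $\sY^\circ:=(\sY\setminus\bigcup\sE_i)|_S$. This is a topological fiber bundle over $S$.

Proposition~\ref{mult} requires a submersion, so we let the arc $\iota$ move. Let $r:=\dim S$. In local coordinates on $\overline S$ at $\iota(0)$, put
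\[
\iota^+(t,u):=\iota(t)+t^Mu,\qquad(t,u)\in\bD\times\bD^r .
\]
Some local function vanishing on $\overline S\setminus S$ has finite vanishing order along $\iota$. Take $M\ge1$ larger than this order. After shrinking, $\iota^+$ maps $\bD^*\times\bD^r$ submersively into $S$. Let $\Delta_i^+\subset\sA^+$ be the pull-backs of $\sE_i\subset\sY$ by $\iota^+$, and let
\[
j:\sA^+\to\sY
\]
be the natural map. It is a submersion where $t\neq0$.

The spaces $\sA^+$ and $\Delta_i^+$ are flat over $\bD^r$, with the smooth fibers $\sA$ and $\Delta_i$ over $u=0$. Moreover $\{t=0\}=A_0\times\bD^r$. Smoothness and transversality are open conditions, and $A_0$ is compact. So after shrinking $\bD$ and $\bD^r$, the map $\sA^+\to\bD^r$ is a submersion, and the divisor
\[
\Sigma:=\big((A_0)_{\rm red}\times\bD^r\big)+\sum\Delta_i^+
\]
is relatively snc over $\bD^r$.

The complement $\sA^{+\circ}:=\sA^+\setminus\Sigma$ is a fiber bundle over $\bD^*\times\bD^r$, so $\pi_1(\sA^{+\circ})=\pi_1(\sA^\circ)$. Hence $\rho$ defines a $Q$-covering $\wh\sA^{+\circ}\to\sA^{+\circ}$. Its local monodromy groups along $\Sigma$ are finite. It therefore extends to a normal branched covering $\wh\sA^+\to\sA^+$. Over a small polydisk, this is a disjoint union of finite coverings branched along coordinate hyperplanes. In particular, $\wh\sA^+$ with its boundary divisors is locally a product in the $u$-direction. Let $\wh\sA$ be its fiber over $u=0$.

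Let $\wh\sX_2:=\sX_2\times_\sX\sX^H$. Over $\sA^\circ$, the map $\pi$ lifts to a $Q$-equivariant map of coverings. Since $\wh\sX_2$ is normal, the lift extends to a holomorphic map $\wh\pi:\wh\sX_2\to\wh\sA$.

\subsection{Counting sections near the special fiber}
Let $P\simeq F\times\bP^d$ be the exceptional divisor over $F$ in $\sX_1\times_\sX\sX^H$. Its conormal bundle is the pull-back of $\cO_{\bP^d}(1)$. Let $P_2=\sum m_EE$ be the pull-back of $P$ to $\wh\sX_2$. It is a compact Cartier divisor.

By equidimensionality, each component $E$ of $P_2$ maps onto a compact prime divisor $D\subset\{t=0\}$ of $\wh\sA$. Let $r_E$ be the ramification index of $\wh\pi$ along $E$. For $\ell\ge1$ put
\[
a_{\ell,D}:=\max_{\wh\pi(E)=D}\lceil\ell m_E/r_E\rceil,\qquad Z_\ell:=\sum_Da_{\ell,D}D .
\]
We view $Z_\ell$ as the subspace of $\wh\sA$ defined by the corresponding divisorial ideal.

Let $D^+$ be the irreducible component of $\{t=0\}\subset\wh\sA^+$ containing $D$. Lift the real coordinate fields of $\bD^r$ to smooth vector fields on $\sA^+$ tangent to all components of $\Sigma$. Their flows near $\{t=0\}$ lift to $\wh\sA^+$, and trivialize the components of $\{t=0\}$ topologically over $\bD^r$. So $D^+$ is proper over $\bD^r$, and its fiber over $0$ is $D$. By the local product structure, $Z_\ell^+:=\sum a_{\ell,D}D^+$ is flat over $\bD^r$. Its fibers $Z_{\ell,u}$ are compact, and $Z_{\ell,0}=Z_\ell$.

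\begin{lem}\label{count}
Let $L$ be a line bundle on $\wh\sA^+$. There is a constant $C$ such that, for very general $u\in\bD^r$ and all $\ell\ge1$,
\[
h^0(Z_{\ell,u},L)\le C\ell^{d+1}.
\]
\end{lem}

\begin{proof}
By Grauert's semicontinuity theorem, applied for each $\ell$, it suffices to prove the bound for $u=0$.

Let $s$ be a local holomorphic function on $\wh\sA$. As $\wh\sX_2$ is normal, $\wh\pi^*s$ vanishes on $\ell P_2$ if and only if it has order at least $\ell m_E$ along each $E$. Equivalently, $s$ has order at least $a_{\ell,D}$ along each $D$. Thus $\cO_{Z_\ell}$ injects into $\wh\pi_*\cO_{\ell P_2}$.

Let $q:P_2\to\bP^d$ be the projection, and let $\mathcal G:=q_*(\wh\pi^*L|_{P_2})$, a coherent sheaf. Filter $\cO_{\ell P_2}$ by the powers of the ideal of $P_2$. The graded pieces are the sheaves $q^*\cO(i)$ with $0\le i<\ell$. Therefore
\[
h^0(Z_\ell,L)\le h^0(\ell P_2,\wh\pi^*L)\le\sum_{i=0}^{\ell-1}h^0(\bP^d,\mathcal G(i))\le C\ell^{d+1}.\qedhere
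\]
\end{proof}

\subsection{Proof of Theorem \ref{key}}

\subsubsection*{Step 1: a Galois covering of the algebraic family}
Fix a very general $t_1\ne0$, so that Lemma~\ref{orbifold} applies and $\gd(X_{t_1},H)=e$. Identify $U_{t_1}$ with the fiber of $\sY^\circ$ over $\iota(t_1)$. Since $\pi_2(S)=0$, the group $\pi_1(U_{t_1})$ is a normal subgroup of $\pi_1(\sY^\circ)$.

Up to inner automorphisms, the conjugation action on this subgroup is induced by diffeomorphisms of $A_{t_1}$ that preserve each $\Delta_i\cap A_{t_1}$. By Lemma~\ref{orbifold}, it preserves the kernel of $\pi_1(U_{t_1})\to G/K$. So it induces automorphisms of $G/K$. Since $H/K$ is characteristic, the subgroup
\[
\Pi:=\ker\big(\pi_1(U_{t_1})\to Q\big)
\]
is normal in $\pi_1(\sY^\circ)$. Let $\wh\sY^\circ\to\sY^\circ$ be the Galois covering with fundamental group $\Pi$. One component of the preimage of $U_{t_1}$ is the $Q$-covering $\wh U_{t_1}$.

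\subsubsection*{Step 2: nonzero Wronskians}
Choose a very general point $x\in X_{t_1}^H$, and put $y:=\wh\pi(x)\in\wh U_{t_1}$. The fibers of $\wh\pi$ over $\wh U_{t_1}$ are compact and connected. By Theorem~\ref{CK}, the $\Gamma$-reduction therefore factors through the submersion $\wh\pi$ near $x$. So $\wh\pi$ maps the germ $(Y_x,x)$ onto a smooth germ of codimension $e$ in $\wh U_{t_1}$.

Choose algebraic local parameters $\xi_1,\dots,\xi_{a+r}$ of $\sY^\circ$ at the image of $y$. We take the last $r$ to be local parameters of $S$, and we take $\{\xi_{e+1}=\dots=\xi_a=0\}\subset\wh U_{t_1}$ transverse to the above germ. Let $\cU\subset\sY^\circ$ be a small affine neighborhood on which the $\xi_i$ are \'etale coordinates and $\cU_a=\cU\cap U_{t_1}$. We may assume that $\cU$ is the complement of a hyperplane section $\{\sigma=0\}$ for an embedding $\sY\subset\bP^R$. Let $\wh\cU\subset\wh\sY^\circ$ be its preimage.

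Assumptions (a)--(d) of \S\ref{setting} now hold. By Proposition~\ref{jets}, we obtain $m$ and $\Phi:\wh\cU\to\sH$ as in \S\ref{wronskian}, with $W_N\not\equiv0$ for all $N$.

\subsubsection*{Step 3: removing the monodromy around $t=0$}
Since $\pi_1(U_{t_1})$ surjects onto $Q$, the group $\pi_1(\wh\sA^{+\circ})$ is an extension of $\pi_1(\bD^*)=\bZ$ by $\Pi$. The infinite cyclic covering of $\wh\sA^{+\circ}$ on which $\log t$ is defined thus has fundamental group $\Pi$. On this covering, $j$ lifts to a map $\wh\jmath$ into $\wh\sY^\circ$.

The deck transformation $\log t\mapsto\log t+2\pi\sqrt{-1}$ changes $\wh\jmath$ by a deck transformation of $\wh\sY^\circ$. So it multiplies $\Phi\circ\wh\jmath$ by a unitary operator. By the spectral theorem, this operator is $\exp(-2\pi\sqrt{-1}\,\Theta)$ with $\Theta$ self-adjoint and $0\le\Theta\le1$. The operator $t^\Theta:=\exp(\Theta\log t)$ satisfies
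\begin{equation}\label{theta}
\|t^\Theta\|\le1,\qquad\|t^{-\Theta}\|\le|t|^{-1},
\end{equation}
and $t^\Theta(\Phi\circ\wh\jmath)$ is single valued.

Put $m':=2(m+c)$, and let $L$ be the pull-back of $\cO_{\bP^R}(m')$ to $\wh\sA^+$. By \eqref{growth} and \eqref{theta},
\[
\Psi:=\sigma^{m'}\,t^\Theta(\Phi\circ\wh\jmath)
\]
is a bounded holomorphic section of $\sH\otimes L$ outside a divisor of $\wh\sA^+$. By normality, its coefficients in an orthonormal basis of $\sH$ extend to elements of $H^0(\wh\sA^+,L)$.

\subsubsection*{Step 4: the order of vanishing}
Fix one of the divisors $D^+$, and an integer $r_0$ such that $a_{r_0\ell,D}\ge\ell$ for all $\ell$. Near a general point of $D^+$, choose a polydisk $\Omega\subset\wh\sA^+$ with coordinates $(z,w,u)$, where $w=(w_1,\dots,w_a)$, such that
\[
D^+\cap\Omega=\{z=0\},\qquad t=z^b,
\]
and $j$ maps $\{z\ne0\}$ submersively into $\cU$.

The fields $\partial_1,\dots,\partial_a$ are tangent to the fibers of $\sY\to\overline S$. They lift to $\{z\ne0\}$ as part of the frame dual to $d\xi_1,\dots,d\xi_a,dz,du_1,\dots,du_r$. So the lifts annihilate $z$ and $u$, and they are meromorphic along $z=0$. Choose an integer $c_3\ge0$ such that the fields $\delta_i:=z^{c_3}\partial_i$ and the section $z^{c_3}\sigma^{-m'}$ of $L^{-1}$ are holomorphic on $\Omega$. For a section $s$ of $L$, or of $\sH\otimes L$, put $s':=z^{c_3}\sigma^{-m'}s$.

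Write $h=h_N$, and consider the holomorphic map
\[
\mathcal W_N:=\bigwedge_{|\alpha|<N}\delta^\alpha\Psi':\ \Omega\to{\textstyle\bigwedge^h}\sH ,\qquad\alpha\in\bN^e.
\]
The $\partial_i$ commute with $z$ and with $t^\Theta$. So \eqref{theta} gives
\begin{equation}\label{compare}
W_N\circ j\le|z|^{-(c_3N+b)h}\,\|\mathcal W_N\| .
\end{equation}
The coefficients of $\mathcal W_N$ are determinants $\det(\delta^\alpha s_i')$ with $s_1,\dots,s_h\in H^0(\wh\sA^+,L)$.

Fix $\ell\ge1$, a very general $u$, and any $w$. Consider the linear map
\[
J:H^0(\wh\sA^+,L)\to\big(\bC\{z\}/(z^\ell)\big)^h,\qquad s\mapsto\big(\delta^\alpha s'(\,\cdot\,,w,u)\big)_{|\alpha|<N}.
\]
Because the $\delta_i$ are holomorphic and annihilate $z$ and $u$, this map factors through $H^0(Z_{r_0\ell,u},L)$. By Lemma~\ref{count}, its image has dimension at most $C(r_0\ell)^{d+1}$. The image is stable under multiplication by $t=z^b$. Hence the $\bC\{z\}$-module that it generates has dimension at most $C'\ell^{d+1}$, where $C':=bCr_0^{d+1}$.

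It follows that the cokernel of the matrix $(\delta^\alpha s_i')(\,\cdot\,,w,u)$ over $\bC\{z\}$ has length at least $\ell h-C'\ell^{d+1}$. Its determinant vanishes at $z=0$ to at least this order. This holds for a dense set of $(w,u)$, so $\mathcal W_N$ vanishes to at least the same order along $\{z=0\}$.

Now fix a positive integer $\lambda$ and take $\ell=\lambda N$. By \eqref{compare}, the function $|z|^{-\nu_N}W_N\circ j$ is locally bounded on $\Omega$, where
\[
\nu_N:=\lambda Nh_N-C'(\lambda N)^{d+1}-(c_3N+b)h_N .
\]
Since $Nh_N\ge N^{e+1}/e!$ and $d<e$, we have
\[
\lim_{N\to\infty}\frac{\nu_N}{Nh_N}=\lambda-c_3 .
\]
For large $\lambda$ this contradicts Proposition~\ref{mult}. Hence $d=e$, and Theorem~\ref{key} is proved.\qed

\section{Invariance of the $\Gamma$-dimension: K\"ahler case}

We apply Theorem~\ref{key} to the algebraic reduction. What remains is an abelian group, which we control by Hodge theory.

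\subsection{The algebraic reduction in families}

\begin{thm}[{\cite[Theorem 2.39]{Cam04}, \cite[Theorem 1.1]{OAI26a}}]\label{abelianity}
A very general fiber of the algebraic reduction of a compact K\"ahler manifold, taken on a smooth K\"ahler model, is special in Campana's sense. A special compact K\"ahler manifold has virtually abelian fundamental group. In particular, the fiber group of the algebraic reduction is virtually abelian.
\end{thm}

Relative algebraic reductions go back to Campana and Fujiki. We need one whose target is projective across the special fiber.

\begin{lem}\label{relalg}
Let $f:\sX\to\bD$ be a family of compact K\"ahler manifolds. After shrinking $\bD$ and a base change $t\mapsto t^b$, there is a meromorphic fibration $\sX\dashrightarrow\sA$ over $\bD$, with $\sA\to\bD$ projective, which induces the algebraic reduction of $X_t$ for very general $t$.
\end{lem}

\begin{proof}
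Let $a$ be the largest value that the algebraic dimension takes on uncountably many fibers. On each of these fibers, choose a line bundle whose sections define a map of rank $a$. Uncountably many of the chosen bundles have the same class $\kappa\in H^2(\sX,\bZ)$.

The Hodge numbers are constant, so the sheaves $R^if_*\cO_\sX$ are free and commute with base change. The image of $\kappa$ in $H^2(\sX,\cO_\sX)=H^0(\bD,R^2f_*\cO_\sX)$ has uncountably many zeros, so it vanishes. Thus $\kappa$ is the class of a line bundle on $\sX$. The line bundles of class $\kappa$ on the fibers are then parametrized by the family of tori $R^1f_*\cO_\sX/R^1f_*\bZ$. This family is proper over $\bD$, and a Poincar\'e bundle exists locally on it.

The loci $\{h^0\ge\nu\}$ in this family are analytic, and have countably many irreducible components in all. Each component maps to a point or onto $\bD$. So for some $\nu$, a component $T$ of $\{h^0\ge\nu\}$ maps onto $\bD$ and contains a chosen bundle with $h^0=\nu$. On the Zariski open subset of $T$ where $h^0=\nu$, the spaces of sections form a vector bundle, by Grauert's theorem. Hence the sections define a map of rank at least $a$ for all points of a dense open subset $T'$ of it.

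Using a desingularization of $T$, choose a small disk $\bD'\to T$, centered over $t=0$, which meets $T'\cap\{t\ne0\}$. We get a line bundle on $\sX\times_\bD\bD'$. By Cartan's Theorem A, finitely many of its sections define a meromorphic map to $\bP^R\times\bD'$ whose image has dimension at least $a+1$. Shrink $\bD'$ so that $\bD'\to\bD$ becomes $t\mapsto t^b$. Let $\sA$ be the Stein factorization of this meromorphic map on a smooth model.

For very general $t$, the map $X_t\dashrightarrow A_t$ is a fibration onto a projective variety of dimension at least $a$, while $X_t$ has algebraic dimension at most $a$. So it is the algebraic reduction.
\end{proof}

\subsection{Abelian normal subgroups}
The next lemma uses that $\Lambda$ is a subgroup of the full fundamental group, and not of a quotient. This is what excludes the phenomenon of Remark~\ref{rem:sharp}. Jiang and Li \cite[\S\S4--5]{JL26} obtain such a statement from the decomposition theorem. We give a direct argument.

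\begin{lem}\label{hodge}
Let $(X,\omega)$ be a compact K\"ahler manifold, and let $\Lambda\triangleleft G=\pi_1(X)$ be free abelian of finite rank. Let $Y\subset X^\Lambda$ be a $\Lambda$-fiber. Then the image $W$ of $H^1(X^\Lambda,\bC)\to H^1(Y,\bC)$ is a sub-Hodge structure.
\end{lem}

\begin{proof}
Let $X^\circ$ be as in Theorem~\ref{CK}, and let $\wh X^\circ\subset X^\Lambda$ be its preimage. The $\Lambda$-fibers are the fibers of a $G$-equivariant proper submersion $q:\wh X^\circ\to B$ onto a connected manifold. Hence the image $\Lambda'$ of $\pi_1(Y)$ in $\Lambda$ is normal in $G$. The fibers lift isomorphically to $X^{\Lambda'}$, and $\Hom(\Lambda,\bC)\to\Hom(\Lambda',\bC)$ is onto. So we may assume that $\pi_1(Y)\to\Lambda$ is surjective.

Let $k:=\dim Y$. We may assume $k>0$, and we scale $\omega$ so that $\int_Y\omega^k=1$. Let $E:=\Lambda\otimes\bC$, with $G$ acting by conjugation.

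\smallskip\noindent\emph{Step 1: $E$ is semisimple.}
The groups $H^1(Y_x,\bR)$, $x\in\wh X^\circ$, form a variation of Hodge structure polarized by $\omega$. It descends to $X^\circ$, and its complexification contains $E^*$ as a local subsystem. A polarized real variation on a Zariski open subset of a compact K\"ahler manifold has semisimple monodromy \cite[\S1.12]{Del87}. Since $\pi_1(X^\circ)\to G$ is onto, $E$ is semisimple.

\smallskip\noindent\emph{Step 2: the inclusion $\Lambda\to E$ extends to a cocycle $G\to E$.}
Choose a smooth map $\phi:\widetilde X\to E$ with $\phi(\lambda x)=\phi(x)+\lambda$ for $\lambda\in\Lambda$. Then $d\phi$ is a closed form on $X^\Lambda$, and $\alpha:=q_*(d\phi\wedge\omega^k)$ is a closed $1$-form on $B$.

We claim that $q^*\alpha$ is exact. Let $\delta\subset X^\Lambda$ be a small holomorphic disk, centered at a general point of a divisor in $X^\Lambda\setminus\wh X^\circ$ and transverse to it. The closure of
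\[
\{(z,x):z\in\delta\setminus\{0\},\ x\in Y_z\}
\]
in $\delta\times X^\Lambda$ is analytic, because the $\Gamma$-reduction is meromorphic. It is proper over $\delta$, because the $Y_z$ have constant volume and hence bounded diameter. Stokes' formula for $d\phi\wedge\omega^k$ on this closure shows that $q^*\alpha$ has period zero on a meridian. Its periods thus factor through $\pi_1(X^\Lambda)=\Lambda$. They vanish on $\pi_1(Y)$, which surjects onto $\Lambda$. This proves the claim.

A primitive of $q^*\alpha$ is constant on the fibers of $q$. Subtracting it from $\phi$, we obtain a new $\phi$, defined over $X^\circ$, with $q_*(d\phi\wedge\omega^k)=0$. For $g\in G$, the function $b_g:=\phi\circ g-g\cdot\phi$ is $\Lambda$-invariant, and $d\,q_*(b_g\omega^k)=0$. So its fiber average $c_g:=q_*(b_g\omega^k)\in E$ is constant. From $b_{gg'}=b_g\circ g'+g\cdot b_{g'}$ we get $c_{gg'}=c_g+g\cdot c_{g'}$. Finally $c_\lambda=\lambda$ for $\lambda\in\Lambda$.

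\smallskip\noindent\emph{Step 3: Hodge types.}
By Step 1 and \cite{Cor88}, the flat bundle defined by $E$ has a harmonic metric. Write its flat connection as $\nabla=\partial+\bar\partial+\theta+\theta^*$, with $\theta$ the Higgs field. Let $\eta$ be the harmonic representative of the class $[c]\in H^1(X,E)$. By \cite[Lemma 2.2]{Sim92},
\[
(\bar\partial+\theta)\eta=(\partial+\theta^*)\eta=0 .
\]
Separating types, we see that $\eta_-:=\eta^{1,0}-\eta^{0,1}$ is closed for the flat connection $\nabla_-:=\partial+\bar\partial-\theta-\theta^*$.

On $Y$ the local system $E$ is trivial. So the pull-back of $\theta$ vanishes, and $\nabla=\nabla_-$ there. In a flat frame, the components of $\eta|_Y$ are closed forms whose classes span $W$. The components of $\eta_-|_Y$ are closed as well. Their periods vanish on loops that are null-homotopic in $X$, because $\eta_-$ is $\nabla_-$-exact on $\widetilde X$. Their classes therefore lie in $\Hom(\Lambda,\bC)=W$. Hence $W$ is spanned by classes of closed forms of types $(1,0)$ and $(0,1)$.
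\end{proof}

\subsection{Proof of Theorems \ref{A} and \ref{B}}

\begin{thm}[=Theorem \ref{B}]\label{thm:kahler}
Let $f:\sX\to\bD$ be a family of compact K\"ahler manifolds. Then $t\mapsto\gd(X_t)$ is constant.
\end{thm}

\begin{proof}
Any point of $\bD$ can serve as the origin. By Lemma~\ref{generic}, it thus suffices to show that $\gd(X_0)=\gd(X_t)$ for very general $t$. For this we may shrink $\bD$ and make a base change.

Let $\sX\dashrightarrow\sA$ be as in Lemma~\ref{relalg}. Its fiber group $K$ is finitely generated, and it is virtually abelian by Theorem~\ref{abelianity}. Choose a characteristic free abelian subgroup $\Lambda\subset K$ of finite index. Then $\Lambda\triangleleft G$, and $\gd(X_t,\Lambda)=\gd(X_t,K)$ for all $t$.

Let $k$ and $\sB$ be given by Lemma~\ref{generic} for $\Lambda$. The set
\[
I:=\{t\in\bD:\gd(X_t,\Lambda)=n-k\}
\]
has countable complement. By Theorem~\ref{key} with $H=K$, it contains $0$.

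Let $\beta\in H_{2k}(\sX^\Lambda,\bR)$ be the common class of the members of $\sB$. Let $\nu\ge0$ be the largest integer for which there are $w_1,\dots,w_\nu\in H^1(\sX^\Lambda,\bR)$ with $(w_1\cup\dots\cup w_\nu)\cap\beta\ne0$. We will show that
\begin{equation}\label{formula}
\gd(X_t)=n-k+\nu/2\qquad\text{for all }t\in I .
\end{equation}
The right side does not depend on $t$, so this proves the theorem.

Fix $t\in I$ and a very general point $x\in X_t^\Lambda$. A member of $\sB$ through $x$ is connected and has dimension $k=\dim Y_x$. By Theorem~\ref{CK}, its support is $Y_x$. So $\beta$ is a positive multiple of $[Y_x]$.

The image $W$ of $H^1(\sX^\Lambda,\bR)=H^1(X_t^\Lambda,\bR)$ in $H^1(Y_x,\bR)$ is defined over $\mathbb Q$, and it is a sub-Hodge structure by Lemma~\ref{hodge}. Hence there is a quotient torus $T$ of the Albanese torus of $Y_x$ such that the map $\alpha:Y_x\to T$ satisfies $W=\alpha^*H^1(T,\bR)$. Let $p:=\dim\alpha(Y_x)$. Any product of more than $2p$ classes in $W$ vanishes. On the other hand,
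\[
\int_{Y_x}\alpha^*\omega_T^p\wedge\omega_t^{k-p}>0
\]
for a flat K\"ahler form $\omega_T$ on $T$ and a K\"ahler form $\omega_t$ on $X_t$. Therefore $\nu=2p$.

Let $Z\subset Y_x$ be an irreducible compact subvariety, with desingularization $Z'$. Since $\Lambda$ is free abelian, the irreducible components of the preimage of $Z$ in $\widetilde X_t$ are compact if and only if $\pi_1(Z')\to\Lambda$ is trivial. This holds if and only if $W$ vanishes on $Z'$, that is, if and only if $\alpha(Z)$ is a point.

Every irreducible compact subvariety of $\widetilde X_t$ through a lift of $x$ projects into $Y_x$. So, if $\alpha$ has maximal rank at $x$, the largest dimension of such a subvariety is $k-p$. By Fubini's theorem this applies to almost every $x$. Theorem~\ref{CK} now gives \eqref{formula}.
\end{proof}

\section{Shafarevich maps and hyperbolicity in families}

\subsection{Proof of Corollary \ref{D}}
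By Theorem~\ref{B} and the connectedness of $\bD$, it suffices to prove the following.

\begin{proposition}\label{stable}
Let $f:\sX\to\bD$ be a family of compact K\"ahler manifolds, and let $H\triangleleft G$ satisfy $\gd(X_t,H)=e$ for all $t$. After shrinking $\bD$, there are an open set $\Omega\subset\sX$ and a surjective proper submersion $\Omega\to\bD^e\times\bD$ over $\bD$ with the following property. For every $t$, its general fibers over $\bD^e\times\{t\}$ are fibers of $\gamma_{(X_t,H)}$.
\end{proposition}

\begin{proof}
Let $\sB$ be as in Lemma~\ref{generic}. For every $t$ and very general $x\in X_t^H$, any member of $\sB$ meeting $Y_x$ is a multiple of $Y_x$. The multiplicity is fixed by the homology class, so this member is unique.

Replace $\sB$ by its normalization. The incidence variety $\sZ$ is irreducible, and the proper map $\sZ\to\sX^H$ has degree one. It has finite fibers over the points of a very general $H$-fiber $Y\subset X_0^H$. By Zariski's main theorem it is an isomorphism near $Y$. We obtain a proper map $q$ with connected fibers from a neighborhood of $Y$ onto a normal Stein space $B\subset\sB$ of dimension $e+1$. The function $t$ descends to $B$.

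Let $b$ be a general point of the divisor $\{t=0\}\subset B$. Then $B$ and the reduced divisor are smooth at $b$, and $q^{-1}(b)$ is an $H$-fiber. By Sard's theorem, $q|_{X_0^H}$ is a submersion onto this divisor along $q^{-1}(b)$. Since $dt$ vanishes nowhere on $\sX^H$, the function $t$ is a coordinate at $b$, and $q$ is a submersion along $q^{-1}(b)$.

The translates of $q^{-1}(b)$ under $G/H$ are equal to it or disjoint from it. Its stabilizer is finite. It permutes the nearby fibers of $q$, since these are the maximal compact connected analytic subsets there. The induced action on $B$ fixes $t$, and it fixes the divisor $\{t=0\}$ pointwise near $b$, because nearby $H$-fibers of $X_0$ have the same stabilizer. Its differential at $b$ is thus the identity, so the action is trivial near $b$. Therefore $q$ descends, over a small polydisk around $b$, to an open subset of $\sX$. The last assertion follows from Theorem~\ref{CK}, by comparing dimensions.
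\end{proof}

\subsection{Proof of Corollary \ref{E}}
We argue as in \cite{DMW24}, with Theorem~\ref{C} in place of semicontinuity. Let $N$ be the rank of the given representation. Let $H$ be the intersection of the kernels of all reductive representations $G\to\GL_N(\bC)$. It is characteristic, and $\gd(X_0,H)=n$. By Theorem~\ref{C}, $\gd(X_t,H)=n$ for all $t$.

The reductive representations form a constructible subset of $\Hom(G,\GL_N(\bC))$. Write it as a finite union of irreducible locally closed sets, and choose a very general point in each. The direct sum of these representations is reductive and has kernel $H$. It is therefore big on every fiber.

By \cite[Theorem C]{CDY22}, a projective manifold with a big reductive representation is pseudo-Brody hyperbolic if and only if it is of general type. By \cite{Siu98}, if one fiber is of general type then all are.\qed

\end{document}
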